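\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\title[Components of spaces of branched coverings]
{Connected components of the spaces of branched coverings over surfaces of positive genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{claim}[subsubsection]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}

\newcommand{\RRR}{{\mathbb R}}
\newcommand{\ZZZ}{{\mathbb Z}}
\newcommand{\CCC}{{\mathbb C}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\FF}{{\mathcal F}}

\begin{document}

\begin{abstract}
We classify the connected components of Hurwitz spaces over a closed oriented surface of positive genus, for arbitrary branching data with at least two simple branch points. In particular, primitive coverings with the same such data lie in one component, whatever their degree. In prime degree one simple branch point suffices. We apply this to circle-valued functions with degenerate saddles.
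\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

Let $Y$ be a closed connected oriented surface of genus $h\geq1$, and $f:X\to Y$ a branched covering of degree $d\geq2$ with $X$ connected. Coverings that differ by a homeomorphism of $X$ will be identified. The local degrees of $f$ over a point of $Y$ form a partition of $d$, the \emph{branching} at this point. A branch point is \emph{simple} if its branching is $(2,1,\ldots,1)$. The covering is \emph{primitive} if it is not a composition of two branched coverings of degrees greater than $1$. In the presence of a simple branch point this means that the monodromy group is $S_d$.

Fix a set $B=\{z_1,\ldots,z_r\}\subset Y$, possibly empty, and arbitrary partitions $\mu_1,\ldots,\mu_r$ of $d$. The \emph{Hurwitz space} $\HH_s$ consists of the coverings which have branching $\mu_i$ at $z_i$ and exactly $s$ other branch points, all simple. These $s$ points will be called \emph{mobile}. The space $\HH_s$ is a finite covering of the configuration space of $s$ points in $Y\setminus B$, and a path in $\HH_s$ will be called a \emph{deformation}. If $\HH_s\neq\emptyset$, then by the Riemann--Hurwitz formula
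\begin{equation}\label{equ:parity}
s+\sum_{i=1}^r\bigl(d-\operatorname{length}(\mu_i)\bigr)\equiv0\pmod 2 .
\end{equation}

The connected components of spaces of maps of surfaces are well understood when all critical points are non-degenerate. For maps to $\RRR$ they were described by Matveev (see~\cite{Kudr}) and Sharko~\cite{Sharko}. For maps to $S^1$, Maksymenko~\cite{Maks} showed that they are distinguished by the homotopy class and the critical type. A covering of a torus is a pair of circle-valued functions, and for coverings the role of Morse maps is played by those with only simple branch points. Over the sphere these were classified by L\"uroth, Clebsch and Hurwitz~\cite{Hur}. In positive genus, after partial results of Berstein and Edmonds~\cite{BE}, the answer is as follows.

\begin{theorem}[D.~Gabai, W.~Kazez~\cite{GK}]\label{th:GK}
If $B=\emptyset$ and $s>0$, then all primitive coverings in $\HH_s$ belong to one connected component.
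\end{theorem}

Much less is known when degenerate critical points are prescribed. Wajnryb~\cite{Waj} treated the sphere with $r\leq2$. For $h\geq1$, Kanev~\cite{Kan} extended a theorem of Graber, Harris and Starr~\cite{GHS} to $r=1$ and $s\geq2d-2$. Vetro~\cite{Vet1} weakened this assumption to a total branching of at least $2d$. For arbitrary $r$, connectedness is known when $s>3d-3$, see~\cite{Vet2,KK}. All the results for $h\geq1$ and $r\geq1$ that are known to me need an amount of branching which grows linearly with $d$.

We show that no condition depending on the degree is needed.

\begin{theorem}\label{th:Main}
Suppose that \eqref{equ:parity} holds, and that either $s\geq2$, or $s=1$ and $d$ is prime. Then the primitive coverings in $\HH_s$ form a non-empty connected space.
\end{theorem}

The surface $Y$ and the set $B$ stay fixed here. Hence the space remains connected if the points of $B$ and a complex structure on $Y$ are allowed to vary, and the corresponding Hurwitz varieties are irreducible. For example, fix a stratum of abelian differentials with at least two simple zeros. Then its primitive degree $d$ coverings of a given flat torus, with the zeros over distinct points, lie on one leaf of the absolute period foliation. Connectedness of isoperiodic sets was known for the principal stratum~\cite{CDF} and for generic periods in other strata~\cite{Win}.

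Imprimitive coverings can be included as well. Let $f\in\HH_s$, $s\geq1$. Call two distinct sheets equivalent if the transposition exchanging them belongs to the monodromy group. This is an invariant equivalence relation, so it defines a factorization
$$X\stackrel{f'}{\longrightarrow}Z\stackrel{\varphi}{\longrightarrow}Y .$$
The covering $f'$ is primitive, and $\varphi$ is branched only over $B$. The \emph{core} of $f$ is the covering $\varphi$ together with the branching of $f'$ at each point of $\varphi^{-1}(B)$.

\begin{theorem}\label{th:core}
Let $s\geq2$. Two coverings belong to the same connected component of $\HH_s$ if and only if their cores are isomorphic.
\end{theorem}

Now return to circle-valued functions. Call $u:M\to S^1=\RRR/\ZZZ$ \emph{harmonic} if it is harmonic for some conformal structure on the surface $M$. Near a critical point such a function, if non-constant, has the form $\operatorname{Re}z^{m+1}+\mathrm{const}$, where $m\geq1$ is the \emph{multiplicity}.

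\begin{cor}\label{cor:circle}
Let $M$ be a closed connected oriented surface, and let $u_0,u_1:M\to S^1$ be harmonic functions which are surjective on $\pi_1$. Suppose that they have the same list of multiplicities, and that this list contains $1$. Then, for some orientation preserving diffeomorphism $\psi$ of $M$, the functions $u_0$ and $u_1\circ\psi$ are joined by a path of harmonic functions with these multiplicities.
\end{cor}

Some simple branching is necessary in these statements, even if all branch points may move. For instance, coverings of a torus with two critical points of local degree $3$ are separated by the parity of a spin structure~\cite{KZ}. The case of $s=1$ and composite $d$ remains open, and our method does not apply to the sphere.

As in~\cite{Maks}, the proof cuts the surface along a level and improves this level by deformations. Gathering the simple branch points in an annulus and looking for a curve with connected preimage go back to~\cite{BE,Gab,GK}. Theorem~\ref{th:GK} is not used, so we obtain a new proof of it.

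\section{Preliminaries}\label{sect:prelim}

Permutations act on the right, and $|\pi|$ denotes the number of cycles of $\pi$, fixed points included. Multiplication by a transposition $(x\,y)$, on either side, joins the cycles of $x$ and $y$ if they are distinct, and splits their common cycle otherwise.

\subsection{Levels and chords}
Fix a non-separating simple closed curve $\lambda\subset Y\setminus B$. A \emph{level} is a simple closed curve which is isotopic to $\lambda$ in $Y\setminus B$ and contains no mobile point. The components of its preimage are its \emph{circles}. They correspond to the cycles of its monodromy, and the \emph{degree} of a circle is the length of the cycle. A level with one circle is \emph{connected}. Composing $f$ with an isotopy of $Y$ fixed on $B$ gives a deformation, so any level can be brought to the position $\lambda$.

The monodromy around a mobile point, read at a nearby base point, is a transposition. We call it the \emph{chord} of the point and regard it as a pair of sheets. A mobile point is \emph{next to} a level if it is the only branch point in an annulus having this level as a boundary curve. We use the following standard moves.

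\begin{enumerate}
\item[(M1)] If a mobile point moves along an embedded arc, the covering changes only near this arc. The chord is carried along the arc by the monodromy of the original covering.
\item[(M2)] Let a mobile point with chord $t$ be next to a level with monodromy $a$, so that the following level has monodromy $at$. Moving the point once around the annulus replaces $t$ by $ata^{-1}$ or $a^{-1}ta$, according to the direction. Here the sheets over the first level keep their numbers.
\item[(M3)] Let three consecutive levels have monodromies $a$, $at_1$, $at_1t_2$. Exchanging the two mobile points between them replaces $(t_1,t_2)$ by $(t_2,t_2t_1t_2)$.
\end{enumerate}

\subsection{Twists}
Let $C$ be a circle of a level. The \emph{twist} along $C$ cuts $X$ along $C$ and reglues it by a generator of the deck group of $C$ over the level. The result is a covering with the same branching. Twists along disjoint circles commute, and the order of a twist divides the degree of $C$.

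Consider an annulus whose only branch point is mobile. Its preimage consists of annuli and one pair of pants. The pants have two boundary circles of some degrees $k,l$ on one side, and one of degree $k+l$ on the other. They are determined up to isomorphism by $k$ and $l$, because a chord cutting a cycle into given lengths is unique up to rotation. Hence two ways of gluing such pants to three given circles differ by twists.

\begin{lemma}\label{lm:twist}
If $\gcd(k,l)=1$, then the twist along each boundary circle of the pants is realized by a deformation supported in the annulus.
\end{lemma}
\proof
Moving the point once around the annulus composes $f$ with opposite Dehn twists along the two boundary curves. A Dehn twist of $Y$ changes the covering by the twists along all circles over its curve. The contributions of the annular components cancel. What remains is a simultaneous twist along the three boundary circles of the pants. The numbers $k$, $l$, $k+l$ are pairwise coprime, so each of the three twists is a power of this operation.
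\endproof

\subsection{Relations generated by chords}
Let $S$ be a compact connected triangulated surface, possibly with boundary. Consider coverings of $S$ with exactly one branch point $P$, which is simple and lies inside a triangle. Number the sheets over every vertex. Then each oriented edge $e$ carries a permutation $\rho(e)$. If $v$ is a vertex of the triangle containing $P$, the monodromy around this triangle based at $v$ is the \emph{chord at $v$}.

When $P$ crosses an edge $e$ going from $v$ to $w$, the permutation $\rho(e)$ is replaced by
\begin{equation}\label{equ:cross}
t\rho(e)=\rho(e)t',
\end{equation}
where $t$ and $t'$ are the chords at $v$ and $w$. These two chords, and the permutations of the other edges, do not change.

Let $\FF$ be a non-empty family of such coverings, closed under crossing interior edges. Denote by $\approx_v$ the equivalence relation on the sheets over $v$ generated by the chords at $v$ of all members of $\FF$.

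\begin{lemma}\label{lm:relation}
Suppose that for every oriented edge $e=vw$ the permutations $\rho(e)$ of any two members of $\FF$ differ on the right by a product of chords at $w$ of members of $\FF$. Then, for each member, $\rho(e)$ carries $\approx_v$ onto $\approx_w$.
\end{lemma}
\proof
Let $t$ be the chord at $v$ of some member. By crossing edges incident to $v$, move $P$ to a triangle containing $e$. The chord at $v$ is still $t$, and $\rho(e)$ sends it to the chord at $w$. Modulo $\approx_w$, the map $\rho(e)$ is the same for all members. Thus each $\rho(e)$ sends $\approx_v$ into $\approx_w$. Now apply this to the reversed edge.
\endproof

By \eqref{equ:cross}, the hypothesis holds if all members are obtained from one of them by crossing interior edges.

\subsection{Pairs of permutations}
Fix a permutation $\Sigma$ of a finite set $\Omega$. The \emph{type} of a permutation $a$ is the pair $(|a|,|a\Sigma|)$. The sum of its entries has the same parity as $\Sigma$.

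Let $\pi\setminus y$ denote the permutation of $\Omega\setminus\{y\}$ obtained by deleting $y$ from its cycle. We need two reductions.

\emph{Deletion.} Suppose that $y^\Sigma\neq y$. If $a$ fixes $y$, then
$$(a\Sigma)\setminus y=(a\setminus y)(\Sigma\setminus y),$$
and $a\Sigma$ does not fix $y$. So $a$ has type $(i,j)$ if and only if $a\setminus y$ has type $(i-1,j)$ with respect to $\Sigma\setminus y$. The parities of $\Sigma$ and $\Sigma\setminus y$ are opposite.

\emph{Contraction.} Suppose that $x\neq y$ and $y^\Sigma\neq x$, and put $\tau=(x\,y)$. The map $a\mapsto(\tau a)\setminus y$ is a bijection from the permutations with $x^a=y$ to the permutations of $\Omega\setminus\{y\}$. The product $a\Sigma$ is conjugate to $(\tau a)(\Sigma\tau)$, and $\Sigma\tau$ does not fix $y$. Hence this bijection preserves types, if the new type is taken with respect to $(\Sigma\tau)\setminus y$. The latter permutation has the same parity as $\Sigma$.

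In both reductions, if two reduced permutations differ by a transposition, then so do the original ones.

The next lemma is classical, see~\cite{Hus,Ber}.

\begin{lemma}\label{lm:even}
If $\Sigma$ is even, then there is a permutation of type $(1,1)$.
\end{lemma}
\proof
This is trivial if $\Omega$ has one element. Otherwise there are $x\neq y$ with $y^\Sigma\neq x$; for two elements this holds because $\Sigma=1$. Apply contraction and induction.
\endproof

Assume that $\Omega$ has at least two elements, and define a graph $\Gamma(\Sigma)$ as follows.
\begin{itemize}
\item If $\Sigma$ is odd, the vertices are the permutations of types $(1,2)$ and $(2,1)$.
\item If $\Sigma$ is even, the vertices are the permutations of type $(1,1)$, together with those of types $(2,2)$ and $(3,1)$ which have a fixed point.
\end{itemize}
Two vertices are adjacent if they have the form $a$ and $ua$ with $u$ a transposition.

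\begin{lemma}\label{lm:graph}
The graph $\Gamma(\Sigma)$ is connected.
\end{lemma}
\proof
(1) Let $\Sigma$ be odd. Every vertex of type $(2,1)$ is adjacent to one of type $(1,2)$. So it suffices to join two vertices $a,a_1$ of type $(1,2)$. We use induction on the size of $\Omega$. For two elements $a=a_1$. Otherwise $a_1\Sigma$ moves some point $x$. Put $y=x^{a_1}$. Then $x\neq y$ and $y^\Sigma\neq x$.

The points $x,y$ divide the cycle $a$ into non-empty arcs $[x,y)$ and $[y,x)$. Since $a\Sigma$ has two cycles, there are $p\in[x,y)$ and $q\in[y,x)$ lying in different cycles of $a\Sigma$. The permutation $a'=(p\,q)a$ has type $(2,1)$. Its cycles are $(p,q]$, which contains $y$, and $(q,p]$, which contains $x$.

Let $z$ be the preimage of $y$ under $a'$. Then $a''=(x\,z)a'$ has type $(1,2)$ and sends $x$ to $y$. By contraction and induction, $a''$ is joined to $a_1$.

(2) Let $\Sigma$ be even. A vertex of type $(3,1)$ is adjacent to one of type $(2,2)$: keep a fixed point and join the other two cycles. A vertex $a$ of type $(2,2)$ with fixed point $y$ is adjacent to one of type $(1,1)$: multiply by $(y\,z)$, where $y$ and $z$ lie in different cycles of $a\Sigma$. Finally, for any $y$, a vertex of type $(1,1)$ is adjacent to the vertex of type $(2,2)$ obtained by splitting off $y$ as a fixed point.

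Suppose that $\Sigma$ moves some $y$. By the above, every vertex is joined to one fixing $y$. By deletion, the vertices fixing $y$ span a copy of $\Gamma(\Sigma\setminus y)$, which is connected by (1).

If $\Sigma=1$, then in two steps we can remove any point from a full cycle and reinsert it anywhere. These operations connect all full cycles.
\endproof

\subsection{Normal coverings}\label{subsect:normal}
Here $s=1$ or $s=2$. Let $K\subset Y\setminus B$ be a closed annulus with core $\lambda$ and boundary curves $\lambda_0,\lambda_1$, and let $W=\overline{Y\setminus K}$. Choose an embedded arc $\delta\subset W\setminus B$ from $x_0\in\lambda_0$ to $x_1\in\lambda_1$. Choose also a standard system of simple loops at $x_0$: one around each $z_i$, and two for each of the $h-1$ handles of $W$. We take them to meet $\delta$ only at $x_0$, all on the same side. The sheets over $x_0$ and $x_1$ are identified along $\delta$.

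Suppose that the mobile points lie in $K$. Over $W$ the covering is given by the monodromy $a$ of $\lambda_0$ and the \emph{list}
$$g=(\sigma_1,\ldots,\sigma_r,\alpha_2,\beta_2,\ldots,\alpha_h,\beta_h)$$
of monodromies of the loops. Here $\sigma_i$ has cycle structure $\mu_i$, and there are no other restrictions on $g$. The monodromy of $\lambda_1$ is $c=a\Sigma$, where
$$\Sigma=\Sigma(g)=\sigma_1\cdots\sigma_r[\alpha_2,\beta_2]\cdots[\alpha_h,\beta_h].$$
By \eqref{equ:parity}, $\Sigma$ has the same parity as $s$.

The part of the covering over $K$, with its gluing to the part over $W$, is the \emph{filling}. If $s=2$, we place the mobile points on the two sides of a \emph{middle level} in $K$. The point next to $\lambda_1$, its chord and its pants are called \emph{upper}, and the others \emph{lower}.

\begin{defn}\label{def:normal}
Such a covering is \emph{normal} if $a$ is a vertex of $\Gamma(\Sigma)$ and the filling is connected. If $a$ has type $(1,1)$, we also require the middle level to have a circle of degree $1$.
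\end{defn}

Every vertex of $\Gamma(\Sigma)$ admits a normal filling, obtained by gluing pants of the required degrees.

\section{Proof of Theorem~\ref{th:Main}}\label{sect:proof}

Primitivity is preserved by deformations. Given two coverings, first deform them to have the same mobile points. If $s>2$, add all but two of these points to $B$. It is therefore enough to consider two cases:
\begin{equation}\label{equ:cases}
s=2, \qquad\text{or}\qquad s=1 \text{ and $d$ is prime.}
\end{equation}

Primitive coverings exist in both cases. Take any list $g$. If $s=2$, Lemma~\ref{lm:even} gives a normal covering of type $(1,1)$. Its monodromy group contains a $d$-cycle and a transposition of two neighbours in this cycle, so it is $S_d$. If $s=1$, apply Lemma~\ref{lm:even} to $\Sigma u$, where $u$ is a transposition. This gives a vertex of type $(1,2)$, and a connected covering of prime degree is primitive.

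It remains to prove the following two propositions, in which \eqref{equ:cases} is assumed.

\begin{prop}\label{pr:exist}
Every primitive covering in $\HH_s$ can be deformed to a normal one.
\end{prop}

\begin{prop}\label{pr:unique}
All normal coverings belong to the same component of $\HH_s$.
\end{prop}

\section{Proof of Proposition~\ref{pr:exist}}\label{sect:exist}

\begin{claim}\label{clm:connected}
A primitive covering with a mobile point can be deformed so that $\lambda$ is a connected level.
\end{claim}
\proof
We move one mobile point $P$ and keep the other branch points fixed. Among all coverings obtained in this way, choose one for which $\lambda$ has a circle $A$ of the largest possible degree.

Remove from $Y$ small discs around the branch points other than $P$. Triangulate the rest so that $\lambda$ is a union of edges, and cut it along $\lambda$. We get a connected surface $S$, in which each vertex $v$ of $\lambda$ has two copies $v_+$ and $v_-$.

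Let $\FF$ consist of the coverings obtained from the chosen one by the following moves. The point $P$ may cross any interior edge of $S$. It may cross an edge of $\lambda$ if its chord at the ends of this edge contains no sheet of $A$. These moves leave $A$ intact. By \eqref{equ:cross}, the family $\FF$, regarded over $S$, satisfies the hypothesis of Lemma~\ref{lm:relation}.

Let $v$ be a vertex of $\lambda$. No chord at $v_\pm$ has exactly one sheet in $A$. Otherwise we could move $P$ around $v$ and across $\lambda$, joining $A$ to another circle, which contradicts maximality. Thus the sheets of $A$ form a union of classes for both $\approx_{v_+}$ and $\approx_{v_-}$.

We show that these two relations coincide. They coincide outside $A$, since a chord disjoint from $A$ may cross $\lambda$. By Lemma~\ref{lm:relation}, the monodromy along a path in $S$ from $v_+$ to $v_-$ carries one relation to the other. So they have the same number of classes of each size, and hence this is also true of their restrictions to $A$. Both restrictions are invariant under the monodromy of $\lambda$, which permutes the sheets of $A$ cyclically. Such a relation is determined by the size of its classes. Therefore the restrictions coincide.

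It follows that the relations $\approx_v$ define an equivalence relation on the sheets which is invariant under the whole monodromy group of $f$. It contains a chord, so by primitivity it has only one class. Since $A$ is a union of classes, it contains all the sheets.
\endproof

If $s=1$, move the mobile point next to $\lambda$ without crossing it. After an isotopy the covering is normal. From now on $s=2$, and the mobile points are denoted by $P$ and $Q$.

Suppose that a mobile point is next to a connected level, on either side. The \emph{span} of its chord is the distance between its two sheets in the $d$-cycle of this level, so it is at most $d/2$. Let $\ell$ be the least span that occurs in the component of $f$. Take a covering and a level realizing $\ell$. We may assume that the level has monodromy $a=(0\;1\;\ldots\;d-1)$ and that $P$ has chord $t_1=(0\;\ell)$. The following level has monodromy $at_1$, with cycles
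$$C_1=\{0,\ldots,\ell-1\},\qquad C_2=\{\ell,\ldots,d-1\}.$$

\begin{claim}\label{clm:euclid}
The number $\ell$ divides $d$. The point $Q$ can be moved next to the level $at_1$ so that its chord joins $C_1$ to $C_2$ and consists of two sheets congruent modulo $\ell$.
\end{claim}
\proof
Remove from $Y$ the annulus containing $P$ and small discs around $B$, and let $Q$ move in the remaining surface. The covering over this surface is connected, because one of its boundary curves is a connected level. By Lemma~\ref{lm:relation}, all classes of the relations generated by the chords of $Q$ have the same size, which is at least $2$. So every sheet belongs to some chord. In particular, we can bring $Q$ next to the level $at_1$ with a chord $t_2=(x\,y)$, where $x\in C_1$.

By (M3), any chord of $Q$ in this position can be moved next to the level $a$ without change. Hence its sheets are at distance at least $\ell$ in $\ZZZ/d$. This forces $y\in C_2$.

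Put $e=\gcd(\ell,d)$. By (M2) and the Chinese remainder theorem, $t_2$ can be replaced by any pair
\begin{equation}\label{equ:pairs}
(x'\,y'),\qquad x'\in C_1,\quad y'\in C_2,\quad y'-x'\equiv y-x\pmod e.
\end{equation}
One of these pairs has $y'=\ell$ and $\ell-e\leq x'<\ell$. Its sheets are at distance at most $e$. Therefore $e=\ell$, $x'=0$, and $x\equiv y\pmod\ell$.
\endproof

After an isotopy we may take $K$ to be the annulus between the levels $a$ and $at_1t_2$. Both are connected. Denote them by $\lambda'$ and $\lambda''$ respectively. Over a connected level, a \emph{class} will mean an orbit of the $\ell$-th power of its monodromy. Since $t_1$ and $t_2$ preserve each residue class modulo $\ell$, the classes over $\lambda'$ are invariant under the monodromy of $K$. They are carried across $K$ to the classes over $\lambda''$.

Any two sheets in one class over $\lambda'$ can be made the chord of the point next to $\lambda'$, by a deformation supported in $K$. Indeed, \eqref{equ:pairs} contains all pairs $(0\;\,k\ell)$ with $0<k<d/\ell$. Apply (M3) to such a pair, and then (M2).

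\begin{claim}\label{clm:unit}
$\ell=1$.
\end{claim}
\proof
Let $\eta$ be an embedded arc in $W\setminus B$ from the base point of $\lambda'$ to that of $\lambda''$. Take two sheets in one class $R$ over $\lambda'$, and make them the chord of the point next to $\lambda'$. Move this point along $\eta$ until it is next to $\lambda''$. The level $\lambda''$ has not changed. By (M1), the new chord is the image of our two sheets under the monodromy along $\eta$, and its span is at least $\ell$.

Thus the image of $R$ is a set of $d/\ell$ points on a cycle of length $d$, at mutual distances at least $\ell$. These points must be equally spaced, so they form a class.

Hence all such arcs $\eta$ carry classes to classes. Among them are $\delta$ and, up to homotopy, one of the paths $\gamma^{\pm1}\delta$ for each standard loop $\gamma$ of \S\ref{subsect:normal}, possibly traversed backwards. So the classes are invariant under the monodromy of $W$, as well as that of $K$. They are therefore invariant under the whole monodromy group of $f$. They have $d/\ell\geq2$ elements each, so by primitivity there is only one class.
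\endproof

Now both boundary levels of $K$ are connected, and the middle level has the circle $C_1$ of degree $1$. The covering is normal. This proves Proposition~\ref{pr:exist}.\qed

\section{Proof of Proposition~\ref{pr:unique}}\label{sect:unique}

We show in turn that the component of a normal covering does not depend on the filling, on $a$, or on $g$.

\begin{claim}\label{clm:filling}
Two normal coverings with the same $g$ and $a$ are joined by a deformation supported in $K$.
\end{claim}
\proof
Call a twist \emph{realizable} if it can be achieved by such a deformation. By Lemma~\ref{lm:twist}, all twists along the boundary of pants having a circle of degree $1$ are realizable. A twist along a boundary circle of the filling commutes with deformations supported in $K$. So its realizability may be checked after any such deformation.

If $s=1$, the filling is a pair of pants with degrees $k,d-k,d$. It is unique up to twists, and these are realizable because $d$ is prime. Let $s=2$.

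\emph{Type $(1,1)$.} The filling consists of two pairs of pants with degrees $1,d-1,d$, glued along the middle level. It is unique up to twists, all of which are realizable.

\emph{Type $(2,2)$.} Let $U$ and $A$ be the circles over $\lambda_0$, of degrees $1$ and $d-1$, and let $C_1,C_2$ be the circles over $\lambda_1$. The middle level has one or three circles.

Suppose that it has three. Then the upper chord splits some $C_i$. Since the filling is connected, the lower chord joins one of the two pieces to the other circle $C_j$. The remaining piece has degree less than $d-1$, so it is $U$. We note for later use that the twist along $C_i$ is then realizable. After the move (M3) the upper chord joins $C_i$ to $C_j$, and the middle level is connected.

So we may assume that the middle level is a single circle $D$. Such fillings differ by twists along $C_1,C_2,D$ and $A$. The last two are realizable, because the lower pants contain $U$. The twist along $C_i$ is trivial if $C_i$ has degree $1$. Otherwise the sheets of $C_i$ form an interval of length at least $2$ in the cycle $D$. The lower chord consists of two neighbours in $D$, and by (M2) we can place both in this interval. After (M3) the upper chord splits $C_i$, so the twist along $C_i$ is realizable, as noted above.

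\emph{Type $(3,1)$.} Let $C$ be the circle over $\lambda_1$, and $U,A_1,A_2$ the circles over $\lambda_0$, with $U$ of degree $1$. Both chords split circles. Write the upper chord as $t_1=(p\,q)$, where $p$ lies on the middle circle which is split by the lower chord. By (M2) we may assume that the lower chord is $t_2=(p\,p')$.

The sheets $p,p',q$ lie in the three different cycles of $ct_1t_2$. The move (M3) runs through the three factorizations of the $3$-cycle $t_1t_2$ into two transpositions. Hence we can make the lower pants contain any two of the circles $U,A_1,A_2$.

Choosing $U$ and $A_i$, we see that the twist along $A_i$ is realizable. Now choose $A_1$ and $A_2$. The upper pants are then bounded by $C$, $U$ and a middle circle $D$. Such fillings differ by twists along $C,D,A_1,A_2$, and all of these are realizable.
\endproof

\begin{claim}\label{clm:a}
Two normal coverings with the same list $g$ belong to the same component.
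\end{claim}
\proof
By Lemma~\ref{lm:graph} and Claim~\ref{clm:filling}, it suffices to consider an edge of $\Gamma(\Sigma)$. One of its ends, say $a$, has type $(1,2)$ if $s=1$, and type $(2,2)$ if $s=2$. The other end is $ua$ for a transposition $u$, and in all cases $uc$ is a $d$-cycle.

Choose a normal filling for $a$ in which the point next to $\lambda_1$ has chord $u$, the following level having monodromy $uc$. Move this point across $\lambda_1$, then through $W$ along the side of $\delta$ which is free of loops, and finally across $\lambda_0$. This replaces $a$ and $c$ by $ua$ and $uc$, and does not change $g$.

The new filling is connected, since $\lambda_1$ is now a connected level. If $s=2$, the new middle level is the former $\lambda_0$, which has a circle of degree $1$. So the new covering is normal.
\endproof

An \emph{elementary change} of the list $g$ replaces one of its entries as follows, $\tau$ being any transposition:
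$$\sigma_i'=\tau\sigma_i\tau,\qquad \alpha_j'=\tau\alpha_j,\qquad\text{or}\qquad \beta_j'=\tau\beta_j .$$
Transpositions generate $S_d$, so any two lists are related by elementary changes. The following claim thus completes the proof.

\begin{claim}\label{clm:g}
If $g'$ is obtained from $g$ by an elementary change, then some normal covering with list $g$ can be deformed to a normal covering with list $g'$.
\end{claim}
\proof
Let $W^+$ be the union of $W$ with the annulus containing the mobile point $P$ next to $\lambda_1$. Its boundary monodromies are $a$ and $a\Sigma u$, where $u$ is the chord of $P$.

Moving $P$ in $W^+$ without crossing the standard loops carries $u$ to any place in the word $\Sigma$. On the way, $u$ is conjugated by the part of the word that it passes. Suppose that it arrives at the entry to be changed as the transposition $\tau$. Then let $P$ go around $z_i$, or cross the loop $\alpha_j$, or cross the loop $\beta_j$. Omitting indices, the effect on the word is respectively
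\begin{align*}
\sigma\tau&=\sigma'\cdot(\sigma'^{-1}\tau\sigma'),\\
\tau\alpha\beta\alpha^{-1}\beta^{-1}&=\alpha'\beta\alpha'^{-1}\tau\beta^{-1},\\
\alpha\tau\beta\alpha^{-1}\beta^{-1}&=\alpha\beta'\alpha^{-1}\beta'^{-1}\tau .
\end{align*}
Finally return $P$ to the end of the word. We conclude that there are transpositions $u,u'$, depending only on $g$ and the change, for which $(g,u)$ is deformed to $(g',u')$ inside $W^+$. The boundary monodromies $a$ and $a\Sigma(g)u=a\Sigma(g')u'$ stay fixed, and $a$ is arbitrary.

We now choose $a$ so that $a\Sigma(g)u$ is a $d$-cycle. If $s=1$, then $\Sigma(g)u$ is even, and by Lemma~\ref{lm:even} we may take $a$ to be a $d$-cycle. If $s=2$, then $\Sigma(g)u$ is odd, so it moves some sheet $y$. By deletion and Lemma~\ref{lm:even}, we may take $a$ to fix $y$ and to be a cycle on the other sheets.

With respect to both $\Sigma(g)$ and $\Sigma(g')$, this $a$ has type $(1,2)$ in the first case and $(2,2)$ in the second. Choose a normal filling in which $P$ has chord $u$, and perform the above deformation. The level following $P$ stays connected, so the resulting filling is connected too. We obtain a normal covering with list $g'$.
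\endproof

This proves Proposition~\ref{pr:unique} and Theorem~\ref{th:Main}.

\section{Proofs of Theorem~\ref{th:core} and Corollary~\ref{cor:circle}}\label{sect:appl}

\proof[Proof of Theorem~\ref{th:core}]
The factorization $f=\varphi\circ f'$ is determined by the monodromy group, so it varies continuously along a deformation. The covering $\varphi$ is branched only over the fixed set $B$. Hence its isomorphism class is constant, and so is the branching of $f'$ over $\varphi^{-1}(B)$.

Conversely, identify the cores of $f_0$ and $f_1$. The surface $Z$ has positive genus. The coverings $f_0'$ and $f_1'$ of $Z$ have the same degree and the same branching over $\varphi^{-1}(B)$. Each has $s$ other branch points, all simple. They are primitive, because their monodromy groups contain all transpositions.

By Theorem~\ref{th:Main}, they are joined by a deformation $f'_t$ whose mobile points avoid $\varphi^{-1}(B)$. The condition that two mobile points have the same image in $Y$ has codimension $2$. So after a small perturbation of the path, fixed at the ends, it never occurs. Then $\varphi\circ f_t'$ is a path in $\HH_s$ from $f_0$ to $f_1$.
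\endproof

\proof[Proof of Corollary~\ref{cor:circle}]
Let $u$ be one of the two functions. Then $du=\operatorname{Re}\omega$ for an abelian differential $\omega$, whose zeros have the given multiplicities. The class $\xi=[du]\in H^1(M;\ZZZ)$ is primitive. We will deform $\omega$ within its stratum, keeping $\xi$ fixed.

Multiplying $\operatorname{Im}\omega$ by a positive constant is such a deformation. So we may assume that $\zeta=[\operatorname{Im}\omega]$ satisfies $\xi\cdot\zeta=1$. Choose an integral class $\zeta_1$ with $\xi\cdot\zeta_1=1$, and approximate $d(\zeta-\zeta_1)$, with bounded error, by an integral class in $\xi^\perp$. This gives integral classes $\zeta_d$ with $\xi\cdot\zeta_d=d$ and $\zeta_d/d\to\zeta$ as $d\to\infty$.

The periods relative to the zeros are local coordinates on the stratum~\cite{Vee}. Hence, for every large $d$, a small deformation replaces $\zeta$ by $\zeta_d/d$ and makes the periods between distinct zeros generic. Now multiply the imaginary part by $d$. Integrating the resulting differential, we get a covering of the torus $\CCC/(\ZZZ+i\ZZZ)$ of degree $d$, whose critical points have the given multiplicities and distinct images.

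Do this for $u_0$ and $u_1$ with the same prime $d$, and move the branch points of the two coverings to the same positions. One of these points is simple. By Theorem~\ref{th:Main} with $s=1$, the two coverings are joined by a deformation. Trivialize the resulting family of surfaces and take the real parts of the coverings. This gives the required path, and the trivialization gives $\psi$.
\endproof

\end{document}
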